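# The Gysin triangle for singular schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tabuada and Van den Bergh constructed a Gysin triangle for every $\mathbb A^1$-invariant localizing invariant of dg categories and every closed immersion of smooth schemes. We extend their theorem to closed immersions of local complete intersections, after inverting the characteristic if it is positive. In characteristic zero we also treat arbitrary singularities: every finitary such invariant is nil-invariant and satisfies cdh descent. This gives a Gysin triangle for any closed subscheme of a smooth scheme that is proper over the base field. It also gives an exact criterion for the Gysin triangle of perfect complexes to hold.

## 1. Introduction

Let $k$ be a field. All schemes are of finite type over $k$. An *$\mathbb A^1$-localizing invariant* is a functor $E$ from dg categories over $k$ to a triangulated category $\mathcal T$ satisfying conditions (C1)–(C2) of [TV]. That is, $E$ inverts Morita equivalences, sends exact sequences functorially to distinguished triangles, and inverts $\mathcal C\to\mathcal C[t]$.

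We call $E$ *finitary* if it comes from a functor to a presentable stable $\infty$-category that sends exact sequences to cofibre sequences and preserves filtered colimits. There is a universal finitary $\mathbb A^1$-localizing invariant $\mathcal U$, with values in noncommutative motives [T1].

We write $E(X)=E(\operatorname{Perf}X)$, and $\operatorname{Coh}X$ for the bounded derived category of coherent sheaves. A subscript denotes supports.

### Previous results

For a closed immersion $i:Z\to X$ of **smooth** schemes, Tabuada and Van den Bergh [TV] proved that $i_*:E(Z)\to E(\operatorname{Perf}_ZX)$ is invertible. This gives the Gysin triangle
$$E(Z)\to E(X)\to E(X\setminus Z)\to\Sigma E(Z).$$
For singular $Z$ this fails with perfect complexes: for $\operatorname{Spec}k[t]/t^2\subset\mathbb A^1$, the map $i_*$ is multiplication by $2$ on $KH_0$. The natural replacement is $\operatorname{Coh}$.

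To my knowledge, the results available for singular schemes concern particular invariants, or require an additional hypothesis on $E$.

- Quillen [Q] proved the triangle for the $K$-theory of coherent sheaves. Efimov [E2] recently proved dévissage for $KH$ of abelian categories.
- For periodic cyclic homology in characteristic zero, Brown and Walker [BW] treated complete intersections in smooth schemes. Khan [K2], using work of Preygel, treated all closed immersions over $\mathbb C$.
- Cdh descent is known for $KH$ [Ha, Ci], for periodic cyclic homology in characteristic zero [CHSW], and for all *truncating* invariants [LT]. Being truncating does not follow formally from $\mathbb A^1$-invariance: Efimov [E1] showed that the analogue of $\mathcal U$ over $\mathbb Q[x]$ is not truncating.

### New results

**Theorem A.** *Let $E$ be any $\mathbb A^1$-localizing invariant. Let $i:Z\to X$ be any closed immersion, where $X$ and $Z$ are local complete intersections or, more generally, quasi-smooth derived schemes over $k$. If $\operatorname{char}k=p>0$, assume one of the following:*

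- *(a) $\mathcal T$ is $\mathbb Z[1/p]$-linear;*
- *(b) each of $X$ and $Z$ is Zariski locally a divisor with strict normal crossing support in a smooth scheme.*

*Then $i_*:E(\operatorname{Coh}Z)\to E(\operatorname{Coh}_ZX)$ is invertible. Hence there is a distinguished triangle*
$$E(\operatorname{Coh}Z)\xrightarrow{i_*}E(\operatorname{Coh}X)\to E(\operatorname{Coh}(X\setminus Z))\to\Sigma E(\operatorname{Coh}Z).$$

The schemes may be non-reduced, and $i$ need not have finite Tor-dimension. Smooth schemes satisfy (b), so Theorem A contains the main theorem of [TV] in every characteristic. The hypothesis in characteristic $p$ cannot be omitted in general (Example 3.1).

**Theorem B.** *Let $\operatorname{char}k=0$ and let $E$ be a finitary $\mathbb A^1$-localizing invariant. Then $E(B)\simeq E((\pi_0B)_{\rm red})$ for every connective commutative dg $k$-algebra $B$. Moreover, $X\mapsto E(X)$ satisfies cdh descent on separated $k$-schemes.*

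**Theorem C.** *Let $\operatorname{char}k=0$, and let $i:Z\to X$ be a closed immersion of separated schemes.*

1. *$\mathcal U(X)$ lies in the thick subcategory generated by smooth projective schemes, and so is dualizable. If $X$ is a local complete intersection, the same holds for $\mathcal U(\operatorname{Coh}X)$ and $\mathcal U(\operatorname{Coh}X/\operatorname{Perf}X)$.*
2. *If $X$ is smooth and $Z$ is proper over $k$, with arbitrary singularities, there is a distinguished triangle*
$$\mathcal U(Z)^\vee\to\mathcal U(X)\to\mathcal U(X\setminus Z)\to\Sigma\,\mathcal U(Z)^\vee .$$
3. *Let $X$ and $Z$ be arbitrary and let $i$ have finite Tor-dimension. Then $i_*:E(Z)\to E(\operatorname{Perf}_ZX)$ is invertible for all finitary $\mathbb A^1$-localizing $E$ if and only if it is invertible for $E=KH(\operatorname{Perf}T\otimes-)$ for all smooth projective $T$.*

Since $E(-\otimes\mathcal A)$ is an invariant of the same kind as $E$, Theorems A and B allow coefficients in any dg category $\mathcal A$.

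I do not prove Theorem A for arbitrary singular schemes, or Theorem B for noncommutative algebras.

Theorem A is proved by reduction to monomial equations. Theorem B needs a further ingredient, an algebraic analogue of Connes' Thom isomorphism (Theorem 4.1). It lets us remove odd generators from a dg algebra one at a time.

## 2. Preliminaries

Degrees are homological, and $\pi_*$ denotes the homology of a dg algebra.

Let $\mathcal R$ be a small rigid symmetric monoidal stable $k$-linear $\infty$-category. Let $\mathrm{Cat}_{\mathcal R}$ be the $\infty$-category of small idempotent-complete stable $\mathcal R$-linear categories. Tensor product over $\mathcal R$ preserves exact sequences [HSS]. For $\mathcal R=\operatorname{Perf}k$ we get $\mathrm{Cat}_k$, the $\infty$-category of dg categories up to Morita equivalence.

A *homology theory* on $\mathrm{Cat}_{\mathcal R}$ is a sequence of functors $H_n$ to abelian groups, with natural long exact sequences for exact sequences of categories, such that $H_*(\mathcal C)\to H_*(\mathcal C[t])$ is bijective. A functor inverted by $H_*$ is an *$H$-equivalence*.

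An $\mathbb A^1$-localizing invariant gives homology theories $\operatorname{Hom}_{\mathcal T}(b,\Sigma^{-n}E(-))$ for $b\in\mathcal T$ (see [TV, §4.2] for naturality). By Yoneda's lemma these jointly detect isomorphisms. Homology theories are additive: a cofibre sequence of $\mathcal R$-linear functors $F'\to F\to F''$ gives $H_*(F)=H_*(F')+H_*(F'')$.

We use the localization sequences, with supports, for $\operatorname{Perf}$ [TT] and $\operatorname{Coh}$ [Ke, §1.15], [Ga, §4.1]. An *étale neighbourhood* of a closed subset $W\subset Y$ is an étale map $Y'\to Y$ that is an isomorphism over $W_{\rm red}$. It induces equivalences on $\operatorname{Perf}_W$ and $\operatorname{Coh}_W$.

The first two lemmas adapt arguments of [TV, §6].

**Lemma 2.1.** *Let $B=\bigoplus_{w\ge0}B_{(w)}$ be a dg algebra with an additional weight grading preserved by the differential. Then $B_{(0)}\to B$ is an $H$-equivalence for every homology theory $H$ on $\mathrm{Cat}_k$.*

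*Proof.* The map $B\to B[t]$ given by $b\mapsto t^wb$ in weight $w$ is a homotopy between the identity and the projection onto $B_{(0)}$. ∎

**Lemma 2.2.** *Let $\Lambda$ be a connective commutative dg algebra with a weight grading as above and $\Lambda_{(0)}=k$. Suppose that $\pi_0\Lambda$ is noetherian and each $\pi_j\Lambda$ is finitely generated over it. Let $R$ be a smooth $k$-algebra, and let $\langle R\rangle$ be the thick subcategory generated by $R$ in the derived category of $R\otimes\Lambda$. Then restriction of scalars $\operatorname{Perf}R\to\langle R\rangle$ is an $H$-equivalence.*

*Proof.* By killing cycles, construct a weight-graded semi-free resolution $P\to k$ over $\Lambda$ with finitely many generators in each degree. We may arrange that one generator has weight $0$ and all others have positive weight.

Let $D\subset\operatorname{End}_\Lambda(P)$ be the direct sum of the weight-homogeneous components. The map
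$$R\otimes D\to\operatorname{End}_{R\otimes\Lambda}(R\otimes P)$$
is a quasi-isomorphism, because both sides map quasi-isomorphically to $R\otimes\operatorname{Hom}_\Lambda(P,k)$. So the functor in question is extension of scalars along $R\to R\otimes D$.

The complex $\operatorname{Hom}_\Lambda(P,k)$ has weights $\le0$, and its weight $0$ part is $k$. We may therefore replace $D$ by its subalgebra of weights $\le 0$, and $k\to D_{(0)}$ is a quasi-isomorphism. Apply Lemma 2.1 with the weights negated. ∎

Since $R$ is regular, $\langle R\rangle$ consists exactly of the bounded coherent complexes supported on $\operatorname{Spec}R$.

Let $Y$ be smooth and separated, and let $h\in\mathcal O(Y)$. A *chart of depth $r$* is an affine open subset with an étale map to $\mathbb A^m\times\mathbb A^r$ on which $h$ is a unit times
$$x^a=x_1^{a_1}\cdots x_r^{a_r},\qquad a_j\ge1 .$$
Here the $x_j$ are the coordinates of $\mathbb A^r$. Call $h$ *monomial* if charts cover $Y$. This holds when $h$ defines a divisor with strict normal crossing support.

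**Lemma 2.3.** *Let $\mathcal P$ be a property of pairs $(Y,h)$ with $Y$ smooth and separated. Suppose that:*

1. *For affine $Y$, $\mathcal P$ holds for $h=1$ and is unchanged when $h$ is multiplied by a unit.*
2. *If $Y'\to Y$ is an étale neighbourhood of $W$, and $\mathcal P$ holds on $Y\setminus W$ and $Y'\setminus W$, then it holds on $Y$ if and only if it holds on $Y'$.*
3. *For $W$ smooth affine, $r\ge1$ and $h=x^a$, if $\mathcal P$ holds on $W\times(\mathbb A^r\setminus0)$ then it holds on $W\times\mathbb A^r$.*

*Then $\mathcal P$ holds whenever $h$ is monomial.*

*Proof.* We induct on a bound $r$ for the depths of the charts. By (2), if $\mathcal P$ holds on two open sets and on their intersection, it holds on their union. An affine open subset of a chart is a chart. By induction on the number of charts, we may thus assume that $Y$ is itself a chart of depth $r$. By (1) we may assume $h=x^a$ and $r\ge1$.

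We use the construction of [MV, §3, Lemma 2.28]. Put $W=\{x=0\}\subset Y$. In $Y\times_{\mathbb A^{m+r}}(W\times\mathbb A^r)$ the locus $x=0$ is $W\times_{\mathbb A^m}W$, in which the diagonal is open and closed. Remove the rest of this locus and call the result $Y'$.

Both $Y'\to Y$ and $Y'\to W\times\mathbb A^r$ are étale neighbourhoods of $W$, compatible with the $x_j$. The three complements of $W$ are covered by charts of depth less than $r$, so $\mathcal P$ holds on them. Now apply (3), and then (2) twice. ∎

## 3. Proof of Theorem A

Fix a homology theory $H$ on $\mathrm{Cat}_k$. Say that a closed immersion $Z\to X$ *satisfies dévissage* if $\operatorname{Coh}Z\to\operatorname{Coh}_ZX$ is an $H$-equivalence. Call it *good* if it satisfies dévissage over every open subset of $X$.

**Step 1. Formal properties.** Let $W\subset X$ be closed, and suppose dévissage holds over $X\setminus W$. By localization and the five lemma, it holds over $X$ if and only if
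$$\operatorname{Coh}_{Z\cap W}Z\to\operatorname{Coh}_{Z\cap W}X\tag{$*$}$$
is an $H$-equivalence. This has two consequences.

- **(F1)** Dévissage has property (2) of Lemma 2.3, because $(*)$ is unchanged on an étale neighbourhood of $W$. In particular, goodness is Zariski local on $X$.
- **(F2)** If $X\to Y$ is good, then $Z\to X$ is good if and only if $Z\to Y$ is good. Indeed, the criterion above shows that $\operatorname{Coh}_ZX\to\operatorname{Coh}_ZY$ is an $H$-equivalence over every open subset of $Y$.

For $Y$ smooth and separated and $f=(f_1,\dots,f_c)\in\mathcal O(Y)^c$, let $V(f)$ be the derived zero locus. Its structure sheaf is the Koszul complex $\mathcal O_Y[\eta_1,\dots,\eta_c]$ with $d\eta_j=f_j$. Up to isomorphism over $Y$, it is unchanged by the action of $GL_c(\mathcal O(Y))$ on $f$.

**Step 2. The immersion $V(f)\to Y$ is good if $f=0$, or if $f=(h,0,\dots,0)$ with $h$ monomial.** Both hypotheses pass to open subsets, so it suffices to prove dévissage.

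Let $f=0$. By (F1) we may take $Y$ affine. Lemma 2.2 with $\Lambda=k[\eta_1,\dots,\eta_c]$ shows that $\operatorname{Coh}Y\to\operatorname{Coh}V(0)$ is an $H$-equivalence. Its composite with $\operatorname{Coh}V(0)\to\operatorname{Coh}Y$ is the identity, which proves this case.

In the monomial case we apply Lemma 2.3, where only (3) needs proof. Let $Y=W\times\mathbb A^r$ and $h=x^a$. Give $\eta_1$ weight $\sum a_j$, and give the $x_j$ and the remaining $\eta_j$ weight $1$. Consider
$$\operatorname{Coh}W\to\operatorname{Coh}_WV(f)\to\operatorname{Coh}_WY .$$
By Lemma 2.2 for $\Lambda=k[x,\eta]$ and for $\Lambda=k[x]$, the first functor and the composite are $H$-equivalences. Hence so is the second functor, which is $(*)$.

**Step 3. The immersion $V(f)\to Y$ is always good if $\operatorname{char}k=0$, or if $\operatorname{char}k=p$ and $p$ is invertible on $H_*$.** It suffices to prove dévissage for $Y$ affine and connected and $f\ne0$. In characteristic $p$, it suffices to treat the homology theory $H\otimes\mathbb Z_{(\ell)}$ for each prime $\ell\ne p$.

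First blow up the ideal $(f_1,\dots,f_c)$. Then apply Hironaka's theorem [Hi] in characteristic $0$, or Gabber's prime-to-$\ell$ alteration theorem [IT, Theorem 2.1] in characteristic $p$. We obtain a projective, generically finite map $\pi:Y'\to Y$ with these properties:

- $Y'$ is connected and smooth over a finite extension $k'$ of $k$;
- the degree $\delta$ of $\pi$ is invertible on $H_*$;
- the ideal $(f_1,\dots,f_c)\mathcal O_{Y'}$ is invertible, and its divisor has strict normal crossing support over $k'$.

Locally on $Y'$, the tuple $f'=\pi^*f$ is therefore $GL_c$-equivalent to $(h,0,\dots,0)$ with $h$ monomial. The restriction of $H$ to $\mathrm{Cat}_{k'}$ is a homology theory. So Step 2 over $k'$, together with (F1), shows that $V(f')\to Y'$ is good.

Since $Y$ is regular, $\pi$ has finite Tor-dimension. So does its derived base change $V(f')\to V(f)$. Base change gives a commutative diagram
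$$\begin{array}{ccccc}
\operatorname{Coh}V(f)&\xrightarrow{\pi^*}&\operatorname{Coh}V(f')&\xrightarrow{\pi_*}&\operatorname{Coh}V(f)\\
\downarrow&&\downarrow&&\downarrow\\
\operatorname{Coh}_{V(f)}Y&\xrightarrow{\pi^*}&\operatorname{Coh}_{V(f')}Y'&\xrightarrow{\pi_*}&\operatorname{Coh}_{V(f)}Y .
\end{array}$$
By the projection formula, each row composes to tensoring with the perfect complex $R\pi_*\mathcal O_{Y'}$, which has rank $\delta$.

By additivity, $K_0(Y)$ acts on $H_*$ of the outer terms. Classes of rank zero in $K_0(Y)$ are nilpotent, so $[R\pi_*\mathcal O_{Y'}]$ acts invertibly. Thus on $H_*$ the outer vertical map is a retract of the middle one, which is an isomorphism.

**Step 4. Conclusion.** Let $H=\operatorname{Hom}_{\mathcal T}(b,\Sigma^{-*}E(-))$. By (F1) we may assume that $X$ is affine. Embed it in $\mathbb A^n$. By (F2) it suffices to show that $X\to\mathbb A^n$ and $Z\to\mathbb A^n$ are good.

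A closed immersion of a quasi-smooth derived scheme in a smooth scheme is locally of the form $V(f)\to Y$. So Step 3 settles characteristic zero and case (a).

For case (b), we claim that goodness of a closed embedding of an affine scheme in a smooth affine scheme is independent of the embedding. Closed immersions of smooth schemes are good by [TV], so by (F2) we may enlarge the ambient scheme at will. Given embeddings $\alpha$ into $\mathbb A^n$ and $\beta$ into $\mathbb A^m$, the embeddings $(\alpha,0)$, $(\alpha,\beta)$ and $(0,\beta)$ differ by automorphisms of $\mathbb A^{n+m}$. This proves the claim. Case (b) now follows from Step 2 and (F1). ∎

**Example 3.1.** Let $\operatorname{char}k=p$, let $a\in k\setminus k^p$, and put $k'=k(a^{1/p})$. Take $X=\mathbb A^1$, $Z=V(t^p-a)$ and $E=KH(-\otimes_kk')$. Then $\operatorname{Coh}Z\otimes k'=\operatorname{Perf}(k'[\epsilon]/\epsilon^p)$, and $i_*$ induces multiplication by $p$ from $\pi_0E(\operatorname{Coh}Z)=\mathbb Z$ to $\pi_0E(\operatorname{Coh}_ZX)=\mathbb Z$. So Theorem A fails integrally over every imperfect field.

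## 4. A Thom isomorphism for the additive group

From now on $\operatorname{char}k=0$ and schemes are separated. Let $G=\mathbb G_a$ and $\mathcal R=\operatorname{Perf}(BG)=D^b(\operatorname{Rep}G)$. The following is an algebraic analogue of Connes' theorem on crossed products by $\mathbb R$ [Co].

**Theorem 4.1.** *For every homology theory $H$ on $\mathrm{Cat}_{\mathcal R}$, the forgetful functor $\mathcal R\to\operatorname{Perf}k$ is an $H$-equivalence.*

*Proof.* Let $G$ act on $\mathbb P^1$ by translating $y=x_1/x_0$. The action is generated by the derivation $\partial$ with $\partial x_1=x_0$ and $\partial x_0=0$. Put
$$\mathsf P=\operatorname{Perf}[\mathbb P^1/G],\qquad \mathsf V=\operatorname{Perf}[\mathbb A^1/G]=\operatorname{Perf}k .$$
These stacks are smooth and perfect [BFN]. The two categories, and likewise $\mathsf P[t]$ and $\mathsf V[t]$, are bounded derived categories of equivariant coherent sheaves.

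There is an exact sequence $\mathsf T\to\mathsf P\to\mathsf V$. By the Artin–Rees argument of [Ke, §1.15], we have $\mathsf T=D^b(\mathcal A)$, where $\mathcal A$ is the category of equivariant coherent sheaves supported at $\infty$. Let $\iota:\mathcal R\to\mathsf T$ be pushforward from the fixed point $\infty$.

*Reduction to surjectivity of $H_*(\iota)$.* The projective bundle formula and the sequence $0\to\mathcal O(-1)\xrightarrow{x_0}\mathcal O\to\mathcal O_\infty\to0$ show that
$$(-\otimes\mathcal O,\ -\otimes\mathcal O_\infty):H_*(\mathcal R)^{\oplus2}\to H_*(\mathsf P)$$
is bijective. If $H_*(\iota)$ is surjective, then $H_*(\mathsf T)$ maps isomorphically onto the second summand. The long exact sequence then identifies the first summand with $H_*(\mathsf V)$, which is the assertion.

*A difference map.* Let $\mathsf D=\mathsf P\times_{\mathsf V}\mathsf P$. Its objects are pairs of objects of $\mathsf P$ with an isomorphism over $\mathbb A^1$. Embed $\mathsf T$ by $N\mapsto(N,0)$. The second projection $\mathsf D\to\mathsf P$ is split by the diagonal $\Delta$.

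The sequence $\mathsf T\to\mathsf D\to\mathsf P$ is exact. Indeed, filtered colimits commute with fibre products, so mapping spectra in the quotient are
$$\operatorname{Map}_{\mathsf D/\mathsf T}((a,b),(a',b'))=\operatorname{Map}_{\mathsf P/\mathsf T}(a,a')\times_{\operatorname{Map}_{\mathsf V}(a,a')}\operatorname{Map}_{\mathsf P}(b,b')=\operatorname{Map}_{\mathsf P}(b,b').$$
Hence $H_*(\mathsf D)=H_*(\mathsf T)\oplus\Delta_*H_*(\mathsf P)$. Let $\rho$ be the projection onto $H_*(\mathsf T)$. Since $(N,0)\oplus(0,N)=\Delta N$, the functor $N\mapsto(0,N)$ followed by $\rho$ induces $-\mathrm{id}$.

The same decomposition holds for $\mathsf D'=\mathsf P[t]\times_{\mathsf V[t]}\mathsf P[t]$. So $\mathsf D\to\mathsf D'$ is an $H$-equivalence, and evaluation at $t=0$ and at $t=1$ induce the same map $H_*(\mathsf D')\to H_*(\mathsf D)$.

*The homotopy.* An object of $\mathcal A$ is a finite-dimensional vector space $M$ with two nilpotent operators. One is the coordinate $z=1/y$, and the other is the generator $e$ of the $G$-action. They satisfy $[e,z]=-z^2$.

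Let $M_t$ be $M[t]$ with the operator $e-tz$. This operator is nilpotent, because it preserves the finite filtration by the $z^jM[t]$ and agrees with $e$ on the graded pieces. So $M_t$ is a representation of $G$ over $k[t]$.

On $M\otimes k[t,y]$, with $z$ acting on the factor $M$, consider the automorphism
$$\tau=(1-zy)^t=\sum_{j\ge0}\binom tj(-zy)^j .$$
The sum is finite. The commutator with $e+\partial$ is a derivation, and
$$[e+\partial,\,1-zy]=z^2y-z=-z(1-zy).$$
Writing $\tau=\exp(t\log(1-zy))$, we get $[e+\partial,\tau]=-tz\tau$. Equivalently,
$$(e+\partial)\,\tau=\tau\,(e-tz+\partial).$$
So $\tau$ is an equivariant isomorphism $M_t\otimes\mathcal O_{\mathbb A^1}\to M[t]\otimes\mathcal O_{\mathbb A^1}$.

The assignment
$$\Phi(M)=\big(M[t]\otimes\mathcal O_{\mathbb P^1},\ M_t\otimes\mathcal O_{\mathbb P^1},\ \tau\big)$$
is exact and commutes with tensoring by representations of $G$. It therefore defines an $\mathcal R$-linear functor $\Phi:\mathsf T\to\mathsf D'$. Write $\Phi_0,\Phi_1$ for its values at $t=0,1$. Let $\sigma:\mathsf T\to\mathcal R$ be the functor induced by $M\mapsto M_1=(M,e-z)$.

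The functor $\Phi_0$ factors through $\Delta$, so $\rho H_*(\Phi_0)=0$.

To compute $\Phi_1$, put $\mu=x_0-zx_1$. Then $[e+\partial,\mu]=-z\mu$. This gives a natural exact sequence of equivariant sheaves
$$0\to M_1\otimes\mathcal O(-1)\xrightarrow{\ \mu\ }M\otimes\mathcal O\to M\to0,$$
whose last map is evaluation of global sections. Over $\mathbb A^1$ we have $\mu=(1-zy)x_0$. We therefore get a cofibre sequence of $\mathcal R$-linear functors $\mathsf T\to\mathsf D$:
$$\Delta(M_1\otimes\mathcal O(-1))\xrightarrow{(\mu,\,x_0)}\Phi_1(M)\to(M,0)\oplus(0,\iota M_1).$$
By additivity,
$$0=\rho H_*(\Phi_0)=\rho H_*(\Phi_1)=\mathrm{id}-H_*(\iota)H_*(\sigma).$$
Thus $H_*(\iota)$ is surjective. ∎

**Corollary 4.2.** *Let $A$ be a commutative dg algebra and $w\in A$ a cycle of degree $-1$. Suppose that $A$ is semi-free as a module over $k[w]=k\oplus kw$. Then $A\to A/wA$ is an $H$-equivalence for every homology theory $H$ on $\mathrm{Cat}_k$.*

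*Proof.* The unit generates $\mathcal R$, since $G$ is unipotent. Its endomorphism algebra $R\Gamma(G,k)$ is the free commutative algebra on one class of degree $-1$. Hence $\mathcal R\simeq\operatorname{Perf}k[w]$ as symmetric monoidal categories [Lu, 7.1.2.7]. The forgetful functor becomes base change along the augmentation of $k[w]$, which is unique up to homotopy. Apply Theorem 4.1 to $H(-\otimes_{\mathcal R}\operatorname{Perf}A)$, and use $A\otimes^L_{k[w]}k\simeq A/wA$. ∎

## 5. Proof of Theorem B

Let $\Pi=k[u^{\pm1}]$, with $|u|=2$ and zero differential. Tensoring with $\Pi$ moves all even generators of a dg algebra into degree $0$, where resolution of singularities applies to them. The next lemma shows that no information is lost; compare [T2].

**Lemma 5.1.** *For every homology theory $H$ on $\mathrm{Cat}_k$, the map $H_*(k)\to H_*(\Pi)$ is injective.*

*Proof.* Consider the exact sequence $\langle k\rangle\to\operatorname{Perf}k[u]\to\operatorname{Perf}\Pi$. Lemmas 2.2 and 2.1 identify $H_*$ of each of the first two terms with $H_*(k)$. The map between them is zero by additivity, since $k$ is the cone of $u:\Sigma^2k[u]\to k[u]$. ∎

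### 5.1 Towers

In this subsection, $E:\mathrm{Cat}_k\to\mathrm{Sp}$ is a functor of $\infty$-categories that is localizing and $\mathbb A^1$-invariant. It need not preserve filtered colimits. Put $E'=E(-\otimes\Pi)$, and let $L$ be the cdh sheafification of $X\mapsto E'(X)$.

Every localizing invariant of $S$-linear categories, for a ring $S$, sends Nisnevich squares and blow-up squares along regular immersions of $S$-schemes to cartesian squares [TT, K1]. In characteristic zero, a presheaf of spectra with these two properties on smooth schemes agrees on smooth schemes with its cdh sheafification [CHSW, Corollary 3.9 and the proof of Theorem 3.12]. Thus
$$E'(Y)\simeq L(Y)\quad\text{for smooth }Y.\tag{5.1}$$

The fibre of $L(X)\to L(X\times\mathbb A^1)$ is a cdh sheaf in $X$ that vanishes on smooth schemes. It is therefore zero, by resolution of singularities. The homotopy of Lemma 2.1 now gives
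$$L(R)\simeq L(R_{(0)})\quad\text{for every finitely generated }\mathbb N\text{-graded algebra }R.\tag{5.2}$$

A *tower of length $n$* over a smooth $k$-algebra $S$ is a commutative dg algebra
$$A=(S\otimes\Pi)[v_1,\dots,v_n]$$
that is free as a graded-commutative algebra over $S\otimes\Pi$ on generators $v_j$ of degree $0$ or $1$. We require that $d$ vanish on $S\otimes\Pi$ and that $dv_j\in(S\otimes\Pi)[v_1,\dots,v_{j-1}]$.

Let $J\subset A$ be the ideal generated by the elements of odd degree and their differentials. Then $A/J=\overline A\otimes\Pi$ for an ordinary finitely generated $S$-algebra $\overline A$. The formation of $\overline A$ commutes with base change in $S$.

**Proposition 5.2.** *For every tower $A$, the composite*
$$c_A:E(A)\to E'(\overline A)\to L(\overline A)$$
*is an equivalence.*

*Proof.* For a smooth $k$-scheme $Y$ with a map to $\operatorname{Spec}S$, put
$$F_A(Y)=\operatorname{fib}\Big(E(\operatorname{Perf}Y\otimes_S\operatorname{Perf}A)\to L(Y\times_S\operatorname{Spec}\overline A)\Big),$$
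where the fibre product of schemes is the ordinary one. For $Y=\operatorname{Spec}S'$ this is the fibre of $c_{A\otimes_SS'}$.

Both terms, and hence $F_A$, send Nisnevich squares and smooth blow-up squares to cartesian squares. For the first term, $E(-\otimes_S\operatorname{Perf}A)$ is a localizing invariant of $S$-linear categories. For the second, Nisnevich squares and abstract blow-up squares are stable under base change. We deduce the following principle.

> **(P)** Let $I\subset S$ be an ideal. Suppose that $F_A(Y)=0$ for each connected $Y$ on which $I\mathcal O_Y$ is zero or defines a divisor with strict normal crossing support. Then $F_A=0$.

To prove (P), induct on $\dim Y$, with $Y$ connected. If $I\mathcal O_Y\neq0$, Hironaka's principalization theorem gives a sequence of blow-ups in smooth centres after which the ideal defines such a divisor. By induction, $F_A$ vanishes on all the centres and exceptional divisors. So these blow-ups do not change $F_A(Y)$, which is therefore zero.

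We prove the proposition by induction on $n$, for all $S$ at once. The case $n=0$ is (5.1). Let $n\ge1$.

*Case 1: $dv_1=0$.* If $v_1$ is even, then $A$ is a tower of length $n-1$ over $S[v_1]$, and we are done.

If $v_1$ is odd, put $w=u^{-1}v_1$. Filter $A$ by the monomials in $v_n,\dots,v_2$, ordered lexicographically. This shows that $A$ is semi-free over $k[w]$. Corollary 4.2 gives $E(A)\simeq E(A/wA)$. The algebra $A/wA$ is a tower of length $n-1$, and $\overline{A/wA}=\overline A$. So the induction hypothesis applies.

In the remaining cases we may assume that $S$ is a domain and that $dv_1\ne0$. Then $v_1$ is odd, and $f=dv_1$ is a nonzero element of $S$.

*Case 2: $n=1$.* The tower $A$ is pulled back along $f$ from the tower $(k[s]\otimes\Pi)[v]$ with $dv=s$. So $F_A(Y)$ depends only on $Y$ and the function $h=f|_Y$, and it is defined for every pair $(Y,h)$.

Apply (P) with $I=(f)$. If $h=0$, use Case 1 on affine open subsets. If $h$ is monomial, apply Lemma 2.3 to the property that this spectrum vanishes.

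Condition (2) was checked above. For (1), rescaling $v$ multiplies $h$ by any given unit, and for $h=1$ both terms vanish. For (3), let $Y=\operatorname{Spec}R[x_1,\dots,x_r]$ with $R$ smooth, and let $h=x^a$. The tower is quasi-isomorphic to $(R[x]/x^a)\otimes\Pi$, and the comparison map is
$$E'(R[x]/x^a)\to L(R[x]/x^a).$$
By Lemma 2.1 and (5.2) this is the map $E'(R)\to L(R)$, which is an equivalence by (5.1).

*Case 3: $n\ge2$ and $v_2$ is even.* Here $dv_2=gu^{-1}v_1$ for some $g\in S$. From $d^2v_2=0$ we get $gf=0$, so $g=0$. Exchange $v_1$ and $v_2$ and use Case 1.

*Case 4: $n\ge2$ and $v_2$ is odd.* Here $g=dv_2\in S$. Apply (P) with $I=(f,g)$. If $I\mathcal O_Y$ is zero or invertible, then $Y$ is covered by affine open sets on which $g=af$ or $f=ag$ for some function $a$. The same then holds on their intersections.

If $g=af$, replace the first two generators by $v_2-av_1$ and $v_1$. If $f=ag$, replace them by $v_1-av_2$ and $v_2$. In either case we get a tower of length $n$ whose first generator is closed. Case 1 and Zariski descent give $F_A(Y)=0$. ∎

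Call a commutative dg $k$-algebra *finite* if it is free as a graded-commutative algebra on finitely many generators of degrees $\ge0$.

**Corollary 5.3.** *If $B$ is finite, the composite $E'(B)\to E'(\pi_0B)\to L(\pi_0B)$ is an equivalence. If $B\to B'$ is a map of finite algebras that is bijective on $\pi_0$, then $E(B)\to E(B')$ is an equivalence.*

*Proof.* Order the generators of $B$ by degree and rescale them by powers of $u$. This makes $A=B\otimes\Pi$ a tower over $k$.

The ring $\overline A$ is isomorphic to the quotient of $B$ by the ideal generated by its odd elements and their differentials. It is $\mathbb N$-graded by half the degree, and its part of weight zero is $B_0/dB_1=\pi_0B$. The first claim follows from Proposition 5.2 and (5.2).

For the second claim, the homotopy groups of
$$\mathcal C\mapsto\operatorname{fib}\big(E(B\otimes\mathcal C)\to E(B'\otimes\mathcal C)\big)$$
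form a homology theory. It vanishes on $\Pi$ by the first claim. By Lemma 5.1 it vanishes on $k$. ∎

### 5.2 End of the proof

Now let $E$ be finitary, with arbitrary target. For each object $b$ of the target, §5.1 applies to $E_b=\operatorname{Map}(b,E(-))$. Write $L_b$ for the corresponding cdh sheaf. By Yoneda's lemma, the second claim of Corollary 5.3 holds for $E$ itself.

Let $B$ be finite. The homotopy groups of a finite algebra are finitely generated over its $\pi_0$. Killing them one degree at a time gives a sequence $B\to B^1\to B^2\to\cdots$ of finite algebras with the same $\pi_0$, whose colimit is quasi-isomorphic to $\pi_0B$. Since $E$ is finitary, we obtain
$$E(B)\simeq E(\pi_0B).\tag{5.3}$$
The same holds for the finitary invariant $E(-\otimes\Pi)$.

Every finitely generated $k$-algebra $R$ is $\pi_0B$ for some finite $B$. So the first claim of Corollary 5.3 gives $E_b'(R)\simeq L_b(R)$. By Zariski descent, $E_b'\simeq L_b$ on all separated schemes.

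Fix an abstract blow-up square $X_\bullet$. The homotopy groups of the total fibre of $E_b(\operatorname{Perf}X_\bullet\otimes\mathcal C)$ form a homology theory in $\mathcal C$. We have just shown that it vanishes on $\Pi$. By Lemma 5.1 it vanishes on $k$. As $b$ is arbitrary, $E$ sends $X_\bullet$ to a cartesian square. Together with Nisnevich descent, this is cdh descent.

In particular $E(R)\simeq E(R_{\rm red})$ for finitely generated $R$. With (5.3), this gives $E(B)\simeq E((\pi_0B)_{\rm red})$ for finite $B$. Every connective commutative dg algebra is quasi-isomorphic to a filtered colimit of finite ones, and both sides commute with filtered colimits. ∎

## 6. Proof of Theorem C

Let $\mathcal G$ be the thick subcategory generated by the $\mathcal U(T)$ with $T$ smooth and projective. The functor $\mathcal U$ is symmetric monoidal, so the objects of $\mathcal G$ are dualizable and $\mathcal G$ is closed under duals. By [T1, Corollary 2.7],
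$$\operatorname{Map}(\mathcal U(T),\mathcal U(\mathcal C))\simeq KH(\operatorname{Perf}T\otimes\mathcal C).\tag{6.1}$$
A map of motives that is inverted by all $\operatorname{Map}(\mathcal U(T),-)$ is inverted by $\operatorname{Map}(M,-)$ for every $M\in\mathcal G$. Call such a map a *$\mathcal G$-equivalence*.

**(1)** For smooth $X$ this is [TV, Theorem 2.1]. The general case follows from Theorem B, resolution of singularities and induction on dimension.

If $X$ is an affine local complete intersection in $\mathbb A^n$, Theorem A identifies $\mathcal U(\operatorname{Coh}X)$ with the fibre of $\mathcal U(\mathbb A^n)\to\mathcal U(\mathbb A^n\setminus X)$. So it lies in $\mathcal G$. Zariski descent removes the assumption that $X$ is affine. Localization then gives the statement for $\operatorname{Coh}X/\operatorname{Perf}X$.

**(3)** By (1) and localization, both $\mathcal U(Z)$ and $\mathcal U(\operatorname{Perf}_ZX)$ lie in $\mathcal G$. By (6.1), the condition on $KH$ says that $\mathcal U(i_*)$ is a $\mathcal G$-equivalence. It is then invertible by Yoneda's lemma, and universality gives the claim for all finitary $E$. Conversely, each $KH(\operatorname{Perf}T\otimes-)$ is itself a finitary $\mathbb A^1$-localizing invariant.

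**(2)** For a proper scheme $Z$, the pairing $R\Gamma(-\otimes-)$ identifies $\operatorname{Coh}Z$ with $\operatorname{Fun}(\operatorname{Perf}Z,\operatorname{Perf}k)$ [BNP]. Under this identification, pushforward is dual to pullback. We get a natural map
$$\theta_Z:\mathcal U(\operatorname{Coh}Z)\to\mathcal U(Z)^\vee,$$
which is invertible when $Z$ is smooth and projective.

For smooth $Y$ we have $\operatorname{Perf}Y\otimes\operatorname{Coh}Z\simeq\operatorname{Coh}(Y\times Z)$. Moreover, $G$-theory is homotopy invariant [Q] and has no negative homotopy groups [S]. So (6.1) gives
$$\operatorname{Map}(\mathcal U(T),\mathcal U(\operatorname{Coh}Z))\simeq G(T\times Z).$$
By Quillen's localization theorem, this functor of $Z$ is nil-invariant and sends abstract blow-up squares to cocartesian squares. By Theorem B, the same is true of $Z\mapsto\mathcal U(Z)^\vee$. Chow's lemma, resolution of singularities and induction on dimension now show that $\theta_Z$ is a $\mathcal G$-equivalence for every proper $Z$.

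Since $X$ is smooth, Quillen's theorem also shows that $\mathcal U(\operatorname{Coh}Z)\to\mathcal U(\operatorname{Perf}_ZX)$ is a $\mathcal G$-equivalence. Thus $\mathcal U(Z)^\vee$ and $\mathcal U(\operatorname{Perf}_ZX)$ both lie in $\mathcal G$, and both represent the functor $\operatorname{Map}(-,\mathcal U(\operatorname{Coh}Z))$ on $\mathcal G$. They are therefore canonically equivalent. Substituting in the localization triangle of $(X,Z)$ proves (2). ∎
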